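\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{que}{Question}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\Vol{\operatorname{Vol}}
\def\diam{\operatorname{diam}}
\def\tr{\operatorname{tr}}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\p{\partial}
\def\e{\varepsilon}

\begin{document}

\title[Uniqueness of collapsed ancient Ricci flows]
{Uniqueness of collapsed ancient Ricci flows using harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify, without any symmetry assumption, the ancient Ricci flows on the three-sphere which have a flat cylinder $\R\times T^2$ as a backward limit. They form a three-parameter family, and Fateev's solutions are characterized inside it by the equality of two lengths. We also show that a Type II ancient flow on the three-sphere whose isometry group has dimension at least two belongs to this family, or is Perelman's solution, or is the pancake of Bourni-Buttsworth-Lafuente-Langford. The proofs use a version of the Lee-Wan monotonicity for the harmonic map heat flow in which the contraction constant is replaced by a solution of the heat equation.
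\end{abstract}

\maketitle

\section{introduction}

A Ricci flow is called ancient if it exists for all sufficiently negative times. A basic problem is to classify such flows on closed manifolds of low dimension. In dimension three they have non-negative sectional curvature \cite{Chen}, so after passing to the universal cover the problem reduces to $\Sp^2$ and $\Sp^3$. We always place the extinction time at $t=0$. The problem has been solved on $\Sp^2$, and on $\Sp^3$ in the non-collapsed case.

\begin{thm}[Daskalopoulos-Hamilton-\v{S}e\v{s}um \cite{DHS}, Brendle-Daskalopoulos-\v{S}e\v{s}um \cite{BDS}]\label{known}
Up to isometry and scaling,
\begin{enumerate}
\item[(a)] an ancient Ricci flow on $\Sp^2$ is round or is the King-Rosenau solution;
\item[(b)] a $\kappa$-noncollapsed ancient Ricci flow on $\Sp^3$ is round or is Perelman's solution.
\end{enumerate}
\end{thm}

The collapsed case on $\Sp^3$ is open. To describe the examples, we call a smooth pointed limit of $(\Sp^3,g(t_i+t),x_i)$ with $t_i\to-\infty$ a \emph{backward limit}. No rescaling is involved. Fateev \cite{Fateev} found an explicit two-parameter family of ancient flows, which was analysed by Bakas-Kong-Ni \cite{BKN}. These flows have a flat cylinder $\R\times T^2$ as a backward limit, and are the three-dimensional counterparts of the King-Rosenau solution. Bourni-Buttsworth-Lafuente-Langford \cite{BBLL} constructed an $O(2)\times O(2)$-invariant ancient flow, the \emph{pancake}, which has $\R^2\times \Sp^1$ and $\mathrm{Cigar}\times\R$ as backward limits. Its analogue in mean curvature flow is unique in its symmetry class by Bourni-Langford-Tinaglia \cite{BLT}. As far as we know, no corresponding uniqueness theorem was available for either of the Ricci flow examples.

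We call an ancient Ricci flow on $\Sp^3$ a \emph{sausage} if at least one of its backward limits is a flat cylinder $\R\times T^2$. Our main theorem classifies them.

\begin{thm}\label{main}
Let $g(t)$ be a sausage.
\begin{enumerate}
\item[(I)] As $t\to-\infty$, $g(t)$ converges smoothly on an open subset of $\Sp^3$ to a complete flat cylinder $\R\times T$, whose cross-section $T$ bounds two solid tori in $\Sp^3$.
\item[(II)] Let $2\pi\ell_1\le 2\pi\ell_2$ be the lengths of the closed geodesics of $T$ which represent the two meridians, and let $\theta\in(0,\pi/2]$ be the angle between them. Then $(\ell_1,\ell_2,\theta)$ determines the flow up to isometry.
\item[(III)] Every such triple occurs, and the corresponding flow is invariant under a two-torus. It is one of Fateev's solutions if and only if $\ell_1=\ell_2$.
\end{enumerate}
\end{thm}

\begin{rem}
Neither symmetry nor a rate of convergence is assumed. By Lemma~\ref{linear} below, the hypothesis holds as soon as some backward limit has linear volume growth, for instance if $\liminf_{t\to-\infty}\Vol(g(t))/\diam(g(t))<\infty$.
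\end{rem}

Our method comes from the work of Lee-Wan \cite{LW}. They showed that the harmonic map heat flow preserves the $2$-nonnegativity of $g-F^*h$ when $\sec(h)\ge0$ and the Ricci curvature of the domain dominates that of the target, and they deduced rigidity from the equality case. For evolving metrics, the preservation of Lipschitz bounds appears in Bamler-Brendle \cite{BB} and Lee-Tam \cite{LT}. Flower-Lee-Schulze \cite{FLS} combined it with a comparison of volumes to prove uniqueness of Ricci flows from singular initial data, and we conclude in the same way. The harmonic map heat flow is also used in Fang's recent work \cite{Fang} on four-dimensional steady solitons.

For ancient flows there is an obstacle. A Lipschitz constant $1+\e$ at time $t$ can be removed by scaling, but this shifts the extinction time by about $\e|t|$, and compactness arguments give $\e\to0$ with no rate. We therefore let the contraction constant be a solution $u$ of the heat equation, and restore the domination of Ricci curvatures by running the target flow at speed $\max u$. The shift in time is then $\int(\max u-1)\,dt$. For the flows considered here the initial error is concentrated near the tips of the cigars. These tips move at a definite speed, so the heat equation quickly forgets what happened near them, and the shift tends to zero.

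The same argument gives the uniqueness of the pancake. Recall that an ancient flow is of Type II if $\limsup_{t\to-\infty}|t|\max R(\cdot,t)=\infty$, and of Type I otherwise.

\begin{thm}\label{second}
Let $g(t)$ be a Type II ancient Ricci flow on $\Sp^3$ whose isometry group has dimension at least two. Up to isometry and scaling, it is one of the following:
\begin{enumerate}
\item[(a)] Perelman's solution;
\item[(b)] the pancake of \cite{BBLL};
\item[(c)] one of the sausages in Theorem~\ref{main}.
\end{enumerate}
\end{thm}

These theorems do not classify all ancient flows on $\Sp^3$. We do not treat collapsed flows of Type I, nor flows of pancake type with less symmetry. For the latter, the method suggests the following.

\begin{que}
Suppose two ancient Ricci flows on $\Sp^3$ have $\mathrm{Cigar}\times\R$ as a backward limit, and the Gromov-Hausdorff distance between their time slices tends to zero as $t\to-\infty$. Are they isometric?
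\end{que}

\section{Monotonicity with a variable contraction constant}

In this section, $g(t)$ and $h(\tau)$ are Ricci flows on closed connected oriented manifolds $M$ and $N$ of dimension $n\ge2$, and $\Box=\p_t-\Delta_{g(t)}$. Given a smooth function $\tau(t)$, we consider
\begin{equation}\label{HMHF}
\p_tF=\Delta_{g(t),h(\tau(t))}F .
\end{equation}
Let $\lambda_1\ge\dots\ge\lambda_n\ge 0$ be the singular values of $dF$, so that $dF(e_i)=\lambda_i\tilde e_i$ in suitable orthonormal frames. Put $m=\frac12(\lambda_1^2+\lambda_2^2)$. Then $ug-F^*h$ is $2$-nonnegative exactly when $m\le u$. Curvatures of $h$ carry a tilde.

\begin{lma}\label{evo}
If $\sec(h)\ge0$, then along \eqref{HMHF} we have, in the barrier sense,
$$\Box m\le (m-\tau')\sum_{i=1}^2\lambda_i^2\,\widetilde{\Ric}(\tilde e_i,\tilde e_i).$$
\end{lma}

\begin{proof}
Let $H=F^*h(\tau(t))$ and $F_i=dF(e_i)$. The Bochner formula of \cite[Lemma 2.1]{LW}, with one more term coming from the motion of the target, reads
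\begin{align*}
\Box H_{ij}={}&-R_i^kH_{kj}-R_j^kH_{ik}-2\tau'\,\widetilde{\Ric}(F_i,F_j)\\
&+2\sum_k\tilde R(F_i,F_k,F_k,F_j)-2\sum_k\langle\nabla_kF_i,\nabla_kF_j\rangle .
\end{align*}
Fix a point in space-time. Extend $e_1,e_2$ by radial parallel transport in space and by $\p_te_i=\Ric(e_i)$ in time. They remain orthonormal, so $\bar m=\frac12(H(e_1,e_1)+H(e_2,e_2))$ touches $m$ from below. Let $K_{ik}\ge0$ be the sectional curvature of $\tilde e_i\wedge\tilde e_k$. At the chosen point,
$$\Box\bar m\le\sum_{i=1}^2\lambda_i^2\sum_{k\ne i}K_{ik}(\lambda_k^2-\tau').$$
Since $\lambda_k^2\le m$ for $k\ge3$, the algebraic observation in \cite[Proposition 2.1]{LW} gives
$$\sum_{i=1}^2\lambda_i^2\sum_{k\ne i}K_{ik}(\lambda_k^2-m)\le K_{12}(2\lambda_1^2\lambda_2^2-2m^2)=-\tfrac12K_{12}(\lambda_1^2-\lambda_2^2)^2\le0 .$$
The lemma follows from these two inequalities.
\end{proof}

\begin{prop}\label{mono}
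Suppose $\sec(h)\ge0$, and let $u$ satisfy $\Box u=0$ and $u\le\tau'$ on $M\times[t_0,t_1]$. If $f:M\to N$ is smooth and $m\le u$ at time $t_0$, then the solution of \eqref{HMHF} starting from $f$ exists on $[t_0,t_1]$ and satisfies $m\le u$.
\end{prop}

\begin{proof}
On any compact interval of existence, Lemma~\ref{evo} gives $\Box(m-u)\le C(m-u)_+$. Hence $m\le u$ by the maximum principle. This bounds $|dF|$, so the solution extends to $[t_0,t_1]$ by standard parabolic theory.
\end{proof}

We write $P_{t',t}w$ for the value at time $t$ of the solution of $\Box u=0$ with $u(t')=w$. If the flow is defined for $t<0$ and $w\ge0$ is continuous, we put
$$\|w\|_{g,t'}=\max w+\int_{t'}^0\max_M P_{t',t}w\,dt .$$

\begin{prop}\label{criterion}
Let $g(t)$ and $h(t)$, $t\in(-\infty,0)$, have non-negative sectional curvature, and suppose that their volumes tend to zero as $t\to0$. Suppose there are $t_i,t_i'\to-\infty$, diffeomorphisms $\Psi_i:M\to N$ and functions $w_i\ge0$ such that
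$$(1+w_i)^{-1}g(t_i)\le\Psi_i^*h(t_i')\le(1+w_i)g(t_i)$$
and $\|w_i\|_{g,t_i}+\|w_i\circ\Psi_i^{-1}\|_{h,t_i'}\to0$. Then there is a diffeomorphism $F$ with $F^*h(t)=g(t)$ for all $t$.
\end{prop}

\begin{proof}
Let $\sigma$ be a real number with $\sigma\ge\liminf(t_i'-t_i)$. Along a subsequence, choose $\sigma_i\to\sigma$ with $t_i+\sigma_i\ge t_i'$. Since $h$ is non-increasing, $\Psi_i^*h(t_i+\sigma_i)\le(1+w_i)g(t_i)$. Let $u_i=1+P_{t_i,t}w_i$, and choose smooth functions $\tau_i$ with
$$\tau_i(t_i)=t_i+\sigma_i,\qquad \max_M u_i\le\tau_i'\le\max_M u_i+|t_i|^{-2}.$$
Then $\tau_i(t)-t\to\sigma$ and $\tau_i'\to1$ uniformly. Apply Proposition~\ref{mono} with initial map $\Psi_i$. By the uniform gradient bound and interior estimates, the solutions subconverge to a solution $F_t$ of \eqref{HMHF} with $\tau(t)=t+\sigma$, defined for $t<\min\{0,-\sigma\}$. It has degree $\pm1$ and $m\le1$. In particular $\sum\lambda_k^2\le n$, so $\prod\lambda_k\le1$, with equality only if every $\lambda_k$ is $1$. Therefore
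$$\Vol(h(t+\sigma))\le\Vol(g(t)).$$
Letting $t\to0$ shows that $\sigma<0$ is impossible, so $\liminf(t_i'-t_i)\ge0$.

Exchanging the two flows, we obtain $t_i'-t_i\to0$. We may thus take $\sigma=0$ in both directions, and the volumes agree. Hence each $F_t$ is a local isometry of degree $\pm1$, that is, an isometry. Isometries are harmonic, so $F_t$ does not depend on $t$.
\end{proof}

\section{Backward convergence and rigidity}

From now on $g(t)$, $t<0$, is an ancient Ricci flow on $M=\Sp^3$, and constants may depend on the flow. We use the following known facts.
\begin{enumerate}
\item[(F1)] The sectional curvature is positive, and $M$ shrinks to a round point as $t\to0$ \cite{Chen,H82,H86}. In particular $g(t)$ is decreasing and $\Box R=2|\Ric|^2\le R^2$.
\item[(F2)] We have $\p_tR\ge0$, by Hamilton's Harnack inequality \cite{H93}.
\item[(F3)] Suppose a possibly incomplete three-dimensional Ricci flow has $\sec\ge0$ on $[t-r^2,t]$. If $B_t(x,r)$ has compact closure and volume at least $wr^3$, then $R(\cdot,t)\le C(w)r^{-2}$ on $B_t(x,r/4)$. See \cite[Corollary 11.6]{P} and \cite[Section 45]{KL}.
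\item[(F4)] A complete non-compact non-flat ancient flow of bounded curvature on a surface is a cigar soliton \cite{Chu,DS,DHS}.
\end{enumerate}
Following Lai \cite{Lai}, we will apply (F3) on local universal covers.

Let $\mathcal C_\ell$ be the flow $\mathrm{Cigar}\times\R$ whose time slices are isometric to
$$dy^2+\ell^2\tanh^2(y/\ell)\,d\vartheta^2+d\zeta^2,\qquad R=4\ell^{-2}\cosh^{-2}(y/\ell).$$
Here $y$ is the distance to the axis. In the coordinate $z=\ell\log\sinh(y/\ell)$, taken at time zero, the flow is
\begin{equation}\label{model}
\frac{dz^2+\ell^2d\vartheta^2}{1+e^{-2z/\ell+4t/\ell^2}}+d\zeta^2 .
\end{equation}
Away from the axis it converges to a flat metric as $t\to-\infty$. A \emph{cap} is a quotient of $\mathcal C_\ell$ by a screw motion along its axis, where the angle of rotation may be zero. On $\mathcal C_\ell$ and on caps, the function $b=\ell\log\cosh(y/\ell)$ is a multiple of the soliton potential, and
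\begin{equation}\label{potential}
\Box b=-2/\ell,\qquad|\nabla b|\le1,\qquad|b-y|\le\ell .
\end{equation}

\begin{lma}\label{limits}
For $t\le-1$, the curvature is uniformly bounded and the injectivity radius is uniformly bounded below. Every backward limit is complete, non-compact, orientable and defined for all $t\in\R$. If its sectional curvature at time zero is not everywhere positive, then it is flat, or some $\mathcal C_\ell$, or a cap.
\end{lma}

\begin{proof}
The curvature bound follows from (F2). Suppose that at some time $t_1\le-1$ there is a geodesic loop at $x$ whose length $\delta$ is less than the uniform lower bound for the conjugate radius. For $t\in[t_1,-1]$ its length is at most $\delta$. It therefore lifts under $\exp_x^{g(t)}$ to a path from $0$ to a vector $v(t)$ of length at most $\delta$, which depends continuously on $t$. The set of $t$ with $v(t)=0$ is open and closed, and $v(t_1)\ne0$. So $g(-1)$ has a geodesic loop of length at most $\delta$, which bounds $\delta$ from below.

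Backward limits thus exist along subsequences and are eternal. They are not compact, by (F1). In the last assertion, the strong maximum principle \cite{H86} shows that the universal cover splits off a line. The other factor is an eternal surface, so it is flat or a cigar by (F4). In the second case the deck group preserves orientation and acts freely on the axis, so it is trivial or generated by a screw motion.
\end{proof}

Given $\ell_0>0$, define
$$Z_t=\{R(\cdot,t)\ge\ell_0^{-2}\},\qquad\rho(x,t)=d_t(x,Z_t).$$
By (F1) and (F2), $Z_t$ increases with $t$ and $\rho$ is non-increasing in $t$. We say that the flow \emph{has cigar edges} if, for some $\ell_0$,
\begin{enumerate}
\item[(E1)] it has a non-flat backward limit, and each of these is $\mathcal C_\ell$ or a cap, with $\ell\le\ell_0$;
\item[(E2)] $R\le C(1+\rho)^{-2}$ for $t\le-1$.
\end{enumerate}
The curvature bound gives a positive lower bound for $\ell$. So in these limits $Z_t$ is a tube about the axis whose radius is bounded above and below, and $\nabla R\ne0$ on its boundary.

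\begin{lma}\label{drift}
There is $c>0$ with the following property. Suppose $\rho(x,t)\ge1$, and $q\in Z_t$ is a nearest point to $x$. If $(M,g(t),q)$ is sufficiently close to one of the models in {\rm(E1)}, then the upper right derivative of $\rho(x,\cdot)$ at $t$ is at most $-c$. In particular, for a flow with cigar edges there is $t_0$ such that
\begin{equation}\label{eq:drift}
\rho(x,t')\ge\rho(x,t)+c(t-t')\qquad\text{if }t'\le t\le t_0\text{ and }\rho(x,t)\ge1 .
\end{equation}
\end{lma}

\begin{proof}
Let $\gamma$ be a minimizing geodesic from $q$ to $x$. In a model, a geodesic which realizes the distance to the tube is radial, so the integral of $\Ric(\gamma',\gamma')=R/2$ over its first unit of length is at least some $2c>0$. By compactness, $\int_\gamma\Ric(\gamma',\gamma')\ge c$ in $M$. At later times $q$ still belongs to $Z$, so $\rho(x,\cdot)$ is at most the length of $\gamma$. This proves the first claim. Since $\rho(x,\cdot)$ is monotone, it integrates to \eqref{eq:drift}.
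\end{proof}

The next lemma says that the heat equation forgets data placed near the edges.

\begin{lma}\label{heat}
If the flow has cigar edges, then there is $t_0$ such that for all $k>0$ and $t'\le t\le t_0$,
\begin{equation}\label{eq:heat}
P_{t',t}\big[(1+\rho(\cdot,t'))^{-k}\big]\le C_k\big(1+\rho(\cdot,t)+t-t'\big)^{-k}.
\end{equation}
\end{lma}

\begin{proof}
Let $\lambda=\min\{c/4,1/\ell_0\}$. By bounded geometry, $d=d_{t'}(x,\cdot)$ is within a bounded distance of a smooth function $\bar d$ with bounded gradient and Hessian. Using $e^{\lambda\bar d+C(t-t')}$ as a barrier, we see that
\begin{equation}\label{short}
P_{t',t}e^{\lambda d}\le C(\Lambda)e^{\lambda d}\qquad\text{for }0\le t-t'\le\Lambda .
\end{equation}
Since $\rho(\cdot,t')\ge\rho(x,t)-d$, this gives $P_{t',t}e^{-\lambda\rho}\le C(\Lambda)e^{-\lambda\rho}$ for such times.

We claim that for a suitable $\Lambda$ and all sufficiently negative $t$,
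\begin{equation}\label{half}
P_{t-\Lambda,t}e^{-\lambda\rho}\le\tfrac12e^{-\lambda\rho}.
\end{equation}
Take any $(x_i,t_i)$ with $t_i\to-\infty$, and put $v_i(\cdot,t)=e^{\lambda\rho(x_i,t_i)}P_{t_i-\Lambda,t_i+t}e^{-\lambda\rho}$ for $t\in[-\Lambda,0]$. The initial values are locally uniformly Lipschitz and at most $e^{\lambda d(x_i,\cdot)}$. By \eqref{short}, a subsequence converges to a solution $v$ of the heat equation on a backward limit, with at most exponential growth. The maximum principle applies to $v$.

If $\rho(x_i,t_i)\to\infty$, the limit is flat by (E2), and $v(\cdot,-\Lambda)\le e^{-\lambda c\Lambda+\lambda d}$ by \eqref{eq:drift}. We lift to $\R^3$ and use the Euclidean heat kernel, with $\lambda|\xi|\le2\lambda^2\Lambda+|\xi|^2/(8\Lambda)$, to obtain
$$v(x_\infty,0)\le2^{3/2}e^{-\lambda c\Lambda+2\lambda^2\Lambda}\le3e^{-\lambda c\Lambda/2}.$$
If $\rho(x_i,t_i)$ stays bounded, the limit is one of the models. There $|\rho-b|\le C$ at all times, and \eqref{potential} gives $\Box e^{-\lambda b}\ge(\lambda/\ell_0)e^{-\lambda b}$. Hence $v(x_\infty,0)\le Ce^{-\lambda\Lambda/\ell_0}$, with $C$ independent of $\Lambda$ and of the sequence. Choosing $\Lambda$ so that both bounds are less than $1/2$ proves \eqref{half}.

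By iteration, $P_{t',t}e^{-\lambda\rho}\le Ce^{-\mu(\rho+t-t')}$ for some $\mu>0$. Finally, $(1+\rho)^{-k}\le(1+a)^{-k}+e^{\lambda(a-\rho)}$ for every $a\ge0$. Applying $P_{t',t}$ at $x$, with $a=\frac{\mu}{2\lambda}(\rho(x,t)+t-t')$, gives \eqref{eq:heat}.
\end{proof}

Let $U_t=\{\rho(\cdot,t)>1\}$ and $U=\bigcup_{t\le t_0}U_t$.

\begin{prop}\label{flat}
If the flow has cigar edges, then as $t\to-\infty$, $g(t)$ converges locally smoothly on $U$ to a complete flat metric $g_\infty$. Each component of $(U,g_\infty)$ is a backward limit, and for $t\le t_0$,
\begin{equation}\label{eq:flat}
g(t)\le g_\infty\le(1+C\rho^{-2})\,g(t)\qquad\text{on }U_t .
\end{equation}
Along a sequence converging to a non-flat backward limit, $g_\infty$ converges smoothly on $\{\rho>1\}$ to the flat limit of \eqref{model}.
\end{prop}

\begin{proof}
We first improve (E2) by Duhamel's formula, as Lai \cite{Lai} does for steady solitons. We have
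$$R(\cdot,t)\le P_{t',t}R+\int_{t'}^tP_{\sigma,t}(R^2)\,d\sigma .$$
Using (E2) and \eqref{eq:heat} with $k=2$ and $k=4$, and letting $t'\to-\infty$, we obtain $R\le C(1+\rho)^{-3}$. Shi's estimates at scale $\rho$ then give $|\nabla^j\Rm|\le C_j(1+\rho)^{-3}$ for every $j\ge0$. By \eqref{eq:drift}, for $x\in U_t$ and $a\ge0$,
$$\int_{-\infty}^{t-a}|\nabla^j\Rm|(x,\sigma)\,d\sigma\le C_j(\rho(x,t)+a)^{-2}.$$
This gives smooth convergence to a flat metric, together with \eqref{eq:flat}. The rate is uniform, so the last assertion follows too.

For $x\in U$ and $r>0$, the closed ball $\bar B_t(x,r)$ is a compact subset of $U$ once $t$ is sufficiently negative, by \eqref{eq:drift}. It contains the corresponding balls at all earlier times, and every path from $x$ of $g_\infty$-length at most $r$. Hence $g_\infty$ is complete, and $(M,g(t),x)$ converges to the component of $U$ containing $x$.
\end{proof}

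By completeness, a component of $U$ does not change when $\ell_0$ is increased. We can now state the rigidity result used in both theorems. Objects belonging to the second flow carry a tilde.

\begin{prop}\label{rigid}
Let $g(t)$ and $h(t)$ have cigar edges. Suppose there are $t_i,t_i'\to-\infty$, a constant $C$ and diffeomorphisms $\Psi_i$ such that
\begin{enumerate}
\item[(i)] $\e_i:=\max|\Psi_i^*h(t_i')-g(t_i)|_{g(t_i)}\to0$;
\item[(ii)] $\Psi_i(Z_{t_i})$ is within Hausdorff distance $C$ of $\tilde Z_{t_i'}$;
\item[(iii)] $\Psi_i$ maps $\{\rho(\cdot,t_i)\ge C\}$ into $\tilde U$, and $\Psi_i^*h_\infty=g_\infty$ there.
\end{enumerate}
Then the two flows are isometric.
\end{prop}

\begin{proof}
By (i) and (ii), $1+\rho$ and $1+\tilde\rho\circ\Psi_i$ are uniformly comparable. By (i), (iii) and \eqref{eq:flat}, the metric inequality in Proposition~\ref{criterion} holds with
$$w_i=C\min\{\e_i,(1+\rho)^{-2}\}\le C\e_i^{1/4}(1+\rho)^{-3/2}.$$
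Lemma~\ref{heat} gives $\max P_{t_i,t}w_i\le C\e_i^{1/4}(1+t-t_i)^{-3/2}$ for $t\le t_0$, and the maximum does not increase afterwards. Hence $\|w_i\|_{g,t_i}\le C\e_i^{1/4}$. The same holds for $h$, so Proposition~\ref{criterion} applies.
\end{proof}

\section{Uniqueness of sausages}

In this section we show that sausages have cigar edges, and prove the first two parts of Theorem~\ref{main}. We will use the volume estimate of Calabi and Yau: if $\Ric\ge0$ and some point $q$ has distance $\Lambda\ge2r$ from $x$, then
\begin{equation}\label{CY}
\Vol B(x,r)\le C\frac r\Lambda\Vol B(x,2\Lambda).
\end{equation}
This is the Bishop-Gromov inequality for the annulus $B(q,\Lambda+r)\setminus B(q,\Lambda-r)$.

\begin{lma}\label{linear}
Let $(X,x)$ be a backward limit with $\Vol B(x,r)\le Vr$ at time zero, for all $r\ge1$. Then $X$ is either a flat cylinder $\R\times T^2$ with $\diam T^2\le C(V)$, or a cap with $\ell$ and the length of its axis at most $C(V)$. In both cases the flow is a sausage.
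\end{lma}

\begin{proof}
By \eqref{CY}, the growth bound holds about every point, with constant $CV$. If $X$ contains a line, it splits as $\R\times\Sigma$ with $\Sigma$ of area at most $CV$. By Lemma~\ref{limits}, $\Sigma$ is a flat torus of bounded diameter.

Otherwise $X$ has one end. A pointed limit of $X$ along a ray from its soul is again a backward limit and contains a line, so it is a flat cylinder. The minimizing geodesics to the soul become parallel to the $\R$-factor in this limit. Distant level sets of the distance to the soul are therefore graphs over a torus. These level sets are homeomorphic to the unit normal bundle of the soul, so the soul is not a point. It is not a one-sided surface either, since compact subsets of $X$ embed in $\Sp^3$. Hence the soul is a circle, and $X$ is not positively curved. A flat manifold $\R^3/\mathbb Z$ has at least quadratic volume growth, so $X$ is a cap by Lemma~\ref{limits}.

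The cap is asymptotic to a flat cylinder, which is also a backward limit. The area of its cross-section is $2\pi\ell$ times the length of the axis. Both factors are bounded below, so both are bounded above.
\end{proof}

By a \emph{neck} we mean a region which is close in $C^3$ to a long piece of one of these cylinders. The precision and the length are fixed in terms of $V$. The axial directions of overlapping necks are almost parallel, so their cross-sections are graphs over one another. A connected union of necks is therefore a torus bundle over an interval or a circle. The circle does not occur in $\Sp^3$. So the union is a \emph{tube} $T^2\times I$, and the inclusion of each neck is a homotopy equivalence.

\begin{lma}\label{loops}
For each $D\ge1$ there are constants $C$ and $V$ with the following property. Suppose $t\le-1$ and $r\ge8D$, and suppose two loops at $x$ of length at most $D$ are linearly independent in $H_1(B_t(x,r);\R)$. Then, at time $t$,
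\begin{enumerate}
\item[(i)] $\Vol B(x,r/4)\le Cr$, and $R\le Cr^{-2}$ on $B(x,r/8)$;
\item[(ii)] $\Vol B(q,a)\le Va$ for all $q\in B(x,2r)$ and $a\le r/4$.
\end{enumerate}
\end{lma}

\begin{proof}
Call the loops $c_1,c_2$, and let $\hat x$ be a lift of $x$ to the universal cover of $B(x,r)$. The deck transformations $c_1^jc_2^k$ with $|j|,|k|\le r/(8D)$ are distinct and move $\hat x$ by at most $r/4$. Together with Bishop's inequality, this gives
$$C^{-1}r^2\Vol B(x,r/4)\le\Vol B(\hat x,r/2)\le Cr^3 .$$
Since $H_1(M)=0$, we have $B(x,r)\ne M$. Bounded geometry then gives $\Vol B(x,r/4)\ge C^{-1}r$. So (F3) applies on the cover, and (i) follows. As $\diam M\ge r$, assertion (ii) follows from \eqref{CY} with $\Lambda=r/2$, using $B(q,r)\subset B(x,3r)$ and volume comparison.
\end{proof}

\begin{prop}\label{structure}
A sausage has cigar edges, and each of its backward limits is a flat cylinder or a cap. For sufficiently negative $t$, $M$ is the union of a tube and two solid tori of bounded diameter, each of which is close to a neighbourhood of the axis in a cap.
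\end{prop}

\begin{proof}
We first show that a long neck persists backward in time. A similar argument for steady solitons is used in \cite{Lai}. Let $(x_i,t_i)$ be a sequence with limit $\R\times T^2$, and choose $D$ so that $H_1(T^2)$ is generated by two loops of length less than $D/2$. Take $V$ from Lemma~\ref{loops}, and define $\rho$ with $\ell_0=C(V)$ from Lemma~\ref{linear}. Fix a large $i$, put $x=x_i$, and let $c_1,c_2$ be the corresponding loops at $x$.

Let $I\subset(-\infty,t_i]$ be the interval on which both loops have length at most $D$. For $t\in I$, let $r=r(t)$ be the largest radius for which they are independent in $H_1(B_t(x,r);\R)$. A ball of fixed radius shrinks, as a set, when $t$ decreases. Hence $r(t)\ge r(t_i)$, which is as large as we wish. By Lemmas~\ref{linear} and \ref{loops} and compactness, $(M,g(t),q)$ is close to a cylinder or a cap for every $q\in B_t(x,2r)$. In particular $q$ is the centre of a neck if $\rho(q,t)\ge C$.

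It follows that the ball of radius $\min\{\rho(x,t)-C,2r\}$ about $x$ lies in a tube. The loops are independent in the neck at $x$, hence in this tube. By the maximality of $r$ and Lemma~\ref{loops}(i),
$$r/8\le\rho(x,t)\le r+C .$$
The nearest points of $Z_t$ thus lie in $B_t(x,2r)$, and Lemma~\ref{drift} gives $\rho(x,t)\ge\rho(x,t_i)+c(t_i-t)$ on $I$. Along the loops $R\le C\rho(x,t)^{-2}$, so the logarithms of their lengths vary by at most $C/\rho(x,t_i)$ on $I$. This is less than $\log2$ for large $i$. Therefore $I=(-\infty,t_i]$, and $r(t)\ge C^{-1}|t|$ for sufficiently negative $t$.

On the other hand, the curvature bound and the distance distortion estimate \cite[Lemma 8.3(b)]{P} give $\diam(g(t))\le C|t|$. By Lemma~\ref{loops}(i) and volume comparison,
$$\Vol(g(t))\le Cr(t)\le C\diam(g(t)).$$
Now \eqref{CY} shows that Lemma~\ref{linear} applies to every backward limit, with a uniform constant. We enlarge $\ell_0$ accordingly. For sufficiently negative $t$, $M$ is covered by necks and by bounded neighbourhoods of axes of caps. Since $M$ is connected, there are exactly two of the latter, joined by a tube. This gives (E1). If $\rho(q,t)$ is large, then $B_t(q,\rho/2)$ lies in the tube, and Lemma~\ref{loops}(i) gives (E2).
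\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, parts {\rm(I)} and {\rm(II)}]
By Proposition~\ref{structure}, $U_t$ is connected for sufficiently negative $t$. Proposition~\ref{flat} then shows that $(U,g_\infty)$ is a flat cylinder $\R\times T$. At very negative times, $\{0\}\times T$ is a cross-section of the tube, so it bounds two solid tori. This proves (I). Since $M=\Sp^3$, the meridians $m_1,m_2$ form a basis of $H_1(T;\mathbb Z)$. Hence $(\ell_1,\ell_2,\theta)$ determines $(T,\pm m_1,\pm m_2)$ up to isometry.

We next describe the ends of the tube in these coordinates. Let $z$ be the coordinate on $\R$, increasing from the first solid torus to the second. Choose a parallel orthonormal coframe $\alpha,\beta$ on $T$ with $\beta(m_1)=0$. By \eqref{model}, the completion of
$$\Big(\R\times T,\ \frac{dz^2+\alpha^2}{1+e^{-2z/\ell_1}}+\beta^2\Big)$$
is a time slice $\mathcal K_1$ of a cap. Fix $z_*$ so that $\rho>2$ on $\{z\ge z_*-1\}\subset\mathcal K_1$.

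Consider any backward limit $\mathcal K$ based in the component of $Z_t$ in the first solid torus. The set $\{\rho>1\}\subset\mathcal K$, with its flat limit metric, is a half-cylinder. By the last assertion of Proposition~\ref{flat}, the maps which define the convergence subconverge on this set, after translations in $z$, to an isometric embedding into $\R\times T$. This embedding takes cross-sections to cross-sections, and takes the meridian of $\mathcal K$ to $\pm m_1$. It therefore identifies $\mathcal K$ with $\mathcal K_1$.

Interpolating on the collar $\{z_*-1\le z\le z_*\}$, we conclude the following. There are numbers $z_1(t)$ and embeddings into $M$ of an exhausting family of subsets of $\mathcal K_1$, given by $(z,p)\mapsto(z+z_1(t),p)$ for $z\ge z_*$, under which $g(t)$ converges smoothly to $\mathcal K_1$ as $t\to-\infty$. We normalize $z_1(t)$ by requiring that the scalar curvatures agree at one fixed point $(z_*,p_0)$. Since $\p_zR\ne0$ there, $z_1$ is continuous for sufficiently negative $t$. The other end gives $\mathcal K_2$ and $z_2(t)$ in the same way, with $z$ reversed, and $z_2(t)-z_1(t)\to\infty$ as $t\to-\infty$.

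Let $h(t)$ be another sausage with the same triple, and identify the two tori together with their meridians. By continuity, we can choose $t_i,t_i'\to-\infty$ with
$$z_2(t_i)-z_1(t_i)=\tilde z_2(t_i')-\tilde z_1(t_i').$$
On $[z_1(t_i)+z_*,z_2(t_i)-z_*]\times T$, let $\Psi_i$ be the translation by $\tilde z_1(t_i')-z_1(t_i)$. On the two remaining solid tori, define $\Psi_i$ through the embeddings of $\mathcal K_1$ and $\mathcal K_2$. The definitions agree on the overlaps, so $\Psi_i$ is a diffeomorphism. It satisfies (ii) and (iii) of Proposition~\ref{rigid}. For each large $a$, the tensor $\Psi_i^*h(t_i')-g(t_i)$ tends to zero on $\{\rho\le a\}$, and it is bounded by $Ca^{-2}$ elsewhere, by \eqref{eq:flat}. So (i) holds as well, and the flows are isometric.
\end{proof}

\section{Flows with torus symmetry}

In this section we construct the sausages and prove Theorem~\ref{second}. An effective action of a two-torus on $\Sp^3$ is equivalent to the standard one \cite{Neumann}. An invariant metric has the form
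$$ds^2+G_{jk}(s)\,d\vartheta_jd\vartheta_k,\qquad s\in[0,L].$$
The Killing fields $X_j=\p_{\vartheta_j}$ have period $2\pi$. The field $X_1$ vanishes on the circle $\{s=0\}$, and $X_2$ vanishes on $\{s=L\}$. We put
$$A=\sqrt{\det G},\qquad\Phi_j=\max|X_j| .$$
The Codazzi equation gives $\Ric(\p_s,X_j)=0$. So along a Ricci flow the curves orthogonal to the orbits, and hence the angles $\vartheta_j$, do not depend on time. In this section a prime on a function or field denotes $\p_s$. Each statement about one end has a counterpart at the other.

\begin{lma}\label{toric}
Consider an invariant Ricci flow on $\Sp^3$ with $\sec\ge0$, not necessarily ancient. Let $S$ be the shape operator of the orbits.
\begin{enumerate}
\item[(i)] We have $-(L-s)^{-1}\le S\le s^{-1}$ and $\det S\le0$. Thus $|X_1|/s$ is non-increasing and $|X_1|/(L-s)$ is non-decreasing in $s$.
\item[(ii)] $A$ is concave, $\Box\log A=0$, and $\int_MR\le8\pi^2(\Phi_1+\Phi_2)$.
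\item[(iii)] If $|X_1|\le\Phi$ on $[0,s]$ and $s\ge2\Phi$, then $-\p_ts\ge1/(2\Phi)$. Moreover, $-\p_tL\ge1/(4\Phi_1)\ge1/(4L)$.
\end{enumerate}
\end{lma}

\begin{proof}
The bounds on $S$ follow from $S'+S^2\le0$ on $(0,L)$. The orbits are flat, so by the Gauss equation their tangent planes have curvature $-\det S$. Since $X_j'=SX_j$, this proves (i).

Write $R_{ss}=\Ric(\p_s,\p_s)$. The traced Riccati equation gives
$$A''/A=-R_{ss}+2\det S,\qquad R=2R_{ss}-2\det S\le-2A''/A .$$
So $\p_t\log A=R_{ss}-R$ and $\Delta\log A$ both equal $A''/A\le0$. Since $A'(0)=|X_2|(0)$ and $A'(L)=-|X_1|(L)$, we obtain (ii).

Along a normal geodesic, $J=X_1$ is a Jacobi field with $J(0)=0$, $|J'(0)|=1$ and $|J''|\le R_{ss}|J|$. Also $-\p_ts=\int_0^sR_{ss}$. If this integral were less than $1/(2\Phi)$, then $|J'-J'(0)|<1/2$ on $[0,s]$, and $|J(s)|>s/2\ge\Phi$. Similarly, $\int_0^LR_{ss}<1/(4\Phi_1)$ would give $\langle J,J'\rangle(L)>0$. This is impossible, because the smooth invariant function $|X_1|^2$ is critical on $\{s=L\}$. Finally $\Phi_1\le L$ by (i).
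\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, part {\rm(III)}]
Let $G_\infty$ be the matrix with diagonal entries $\ell_1^2,\ell_2^2$ and off-diagonal entry $\ell_1\ell_2\cos\theta$, and let $A_\infty=\sqrt{\det G_\infty}$. By scaling we may assume $\ell_2\le1$.

Choose $K$ so large that $Q=G_\infty^{-1}-K^{-2}I$ is positive definite. Let $\varphi$ be a smooth concave function on $[0,\infty)$ which equals $s$ near $0$ and equals $K$ for $s\ge2K$. For $\Lambda>4K$, the metric
$$ds^2+G_0=ds^2+\varphi(s)^2d\vartheta_1^2+\varphi(\Lambda-s)^2d\vartheta_2^2$$
on $\Sp^3$ has $\sec\ge0$. As in Cheeger \cite{Cheeger}, take its product with the flat torus of metric $Q^{-1}$ and divide by the diagonal action. The result is an invariant metric on $\Sp^3$ with $\sec\ge0$ and $G=(G_0^{-1}+Q)^{-1}\le G_\infty$, with equality on $[2K,\Lambda-2K]$. Run the Ricci flow from this metric at time $0$. It keeps $\sec\ge0$ and $G\le G_\infty$, and it shrinks to a point \cite{H82,H86}. In particular $\Phi_j\le1$.

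We show that the middle torus stays close to $G_\infty$ as long as $L$ is large. The function $-\Box s=\int_0^sR_{ss}+\tr S$ equals $1/s+o(1)$ as $s\to0$. By Lemma~\ref{toric}(i), its derivative is $-|S|^2\ge-s^{-2}-(L-s)^{-2}$, and $\tr S\ge-(L-s)^{-1}$. Together with Lemma~\ref{toric}(iii), this gives
$$-\Box s\ge k(s)-\frac1{L-s},\qquad k(s)=\max\Big\{\frac1s,\frac12\Big\}.$$
Define $W$ on $(0,\infty)$ by $W'(s)=-\exp\big(-\int_1^s(k-\frac14)\big)$ and $W(\infty)=0$. Then $W\sim-e^{-1/4}\log s$ as $s\to0$, while $W$ and $|W'|$ are $O(e^{-s/4})$ at infinity. The function $E=W(s)+W(L-s)$ satisfies
$$\Box E\ge|W'(s)|\Big(\frac14-\frac1{L-s}\Big)+|W'(L-s)|\Big(\frac14-\frac1s\Big).$$
This is non-negative if $s$ and $L-s$ are both at least $4$. If $s<4$ and $L$ is large, the first term is at least $C^{-1}/s$ and the second is at least $-Ce^{-L/4}/s$. Hence $\Box E\ge0$ whenever $L\ge L_0$, for a universal $L_0$.

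Initially $\log(A_\infty/A)\le C_0E$, with $C_0\ge2$ independent of $\Lambda$. The difference $\log(A_\infty/A)-C_0E$ tends to $-\infty$ at both singular orbits. By Lemma~\ref{toric}(ii) and the maximum principle, the inequality persists. In particular,
\begin{equation}\label{middle}
A(L/2)\ge A_\infty\exp(-Ce^{-L/8})\qquad\text{as long as }L\ge L_0 .
\end{equation}

Let $t_\Lambda$ be the time at which $L=L_0$. At this time the diameter is bounded above, and the volume is bounded above and below, by \eqref{middle} and the concavity of $A$. The initial volume tends to infinity with $\Lambda$, and it decreases at a bounded rate by Lemma~\ref{toric}(ii). So $t_\Lambda\to\infty$. By (F3), $R\le C$ at time $t_\Lambda$. Since $tR$ is non-decreasing \cite{H93}, $R\le2C$ on $[t_\Lambda/2,t_\Lambda]$.

After translation in time by $t_\Lambda$, the flows and their torus actions therefore subconverge to an invariant ancient flow on $\Sp^3$. It satisfies $G\le G_\infty$ and \eqref{middle}, and $L\to\infty$ as $t\to-\infty$ by Lemma~\ref{toric}(iii). Hence $G(L/2)\to G_\infty$. Its backward limits have linear volume growth, so it is a sausage by Lemma~\ref{linear}.

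The two components of $Z_t$ are invariant solid tori of bounded diameter, so they contain the singular orbits. The meridians are thus the orbits of $X_1$ and $X_2$, and $\rho\to\infty$ on the middle torus. On the flat cylinder $(U,g_\infty)$ the Killing fields $X_j$ are parallel, and their Gram matrix is $G_\infty$ by \eqref{eq:flat}. So the triple of this flow is $(\ell_1,\ell_2,\theta)$.

Finally, Fateev's solutions are torus invariant, and are parametrized by a scale and a number $k\in(-1,1)$. By the explicit formulas in \cite{Fateev,BKN}, away from the singular orbits they converge, as $t\to-\infty$, to a flat cylinder whose cross-section is a multiple of $d\vartheta_1^2-2k\,d\vartheta_1d\vartheta_2+d\vartheta_2^2$. They therefore realize exactly the triples with $\ell_1=\ell_2$, and part (II) finishes the proof.
\end{proof}

We return to a general invariant ancient flow.

\begin{lma}\label{curv}
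An invariant ancient flow satisfies $R\le C\min\{s,L-s\}^{-2}$ with a universal constant $C$. At any time when $\Phi_1\ge wL$, it satisfies $R\le C(w)L^{-2}$ on $\{s\le L/2\}$.
\end{lma}

\begin{proof}
Let $a=\min\{s,L-s\}$ at the given point, and work in the universal cover $(0,L)\times\R^2$ of the regular part. The ball of radius $a/2$ contains all points reached by moving less than $a/4$ in the orbit and then less than $a/4$ in the normal direction. Since $A$ is concave, its volume is at least $C^{-1}a^3$. Now (F3) gives the first claim.

By Lemma~\ref{toric}(i), $\Phi_1\le2|X_1|(L/2)$. So if $\Phi_1\ge wL$, then $|X_1|\ge ws$ on $[0,L/2]$. The logarithmic derivative of $A/|X_1|$ is $\langle Se,e\rangle\ge-(L-s)^{-1}$, where $e$ is a unit vector tangent to the orbit and orthogonal to $X_1$. Hence $A/A'(0)\ge ws/2$ on $[0,L/2]$. This ratio is the volume element in Fermi polar coordinates about the circle $\{s=0\}$. In the universal cover of $\{s<L\}$, a ball of radius $L/2$ centred on the lift of this circle therefore has volume at least $C^{-1}wL^3$. So (F3) gives the second claim for $s<L/8$, and the first claim covers the rest.
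\end{proof}

\begin{prop}\label{girth}
Suppose an invariant ancient flow is of Type II and is not a sausage. Then, after possibly exchanging the ends, $\Phi_1\le C$ and $R\le Cs^{-2}$ for all sufficiently negative $t$.
\end{prop}

\begin{proof}
We first claim that $\max\{\Phi_1,\Phi_2\}>wL$ at all times, for a small universal $w$. Suppose this fails at time $t_1$, and let $x$ be a point with $s=L/2$ at that time. Put $\phi(t)=\max_j|X_j|(x,t)$ and $a(t)=\min\{s,L-s\}(x,t)$. Consider times $t\le t_1$ for which $\phi\le2\phi(t_1)$. Then $a\ge a(t_1)\ge4\phi$. By Lemma~\ref{toric}(i), the field which vanishes on the singular orbit nearer to $x$ has length at most $2\phi$ between that orbit and $x$. Lemmas~\ref{toric}(iii) and \ref{curv} give
$$-\p_ta\ge\frac1{8\phi(t_1)},\qquad-\p_t\log\phi\le Ca^{-2}.$$
Hence $\log(\phi/\phi(t_1))\le C\phi(t_1)/a(t_1)\le2Cw<\log2$. So $\phi$ is bounded for all $t\le t_1$, and $a\to\infty$. By concavity, $A\le2A(x)$ within distance $a$ of $x$. The backward limits at $x$ then have linear volume growth, and the flow is a sausage by Lemma~\ref{linear}. This proves the claim.

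By Lemma~\ref{toric}(iii), $L^2\ge|t|/2$. If both ratios $\Phi_j/L$ were bounded below, Lemma~\ref{curv} would show that the flow is of Type I. We may therefore assume that $\delta=\Phi_1/L$ satisfies $\liminf_{t\to-\infty}\delta=0$. Whenever $\delta\le w$ we have $\Phi_2>wL$, and so $R\le Cs^{-2}$.

On the circle $\{s=L\}$, put $\eta=|X_1|/L$, and let $0,\pm i\omega$ be the eigenvalues of $\nabla X_1$, with $\omega\ge0$. Suppose $\delta\le w$. The Jacobi equation on $[L/2,L]$, where the curvature is $O(L^{-2})$, and the inequality $\Phi_1\le2|X_1|(L/2)$ give
$$C^{-1}\delta\le\eta+\omega\le C\delta .$$
By (F2) and Shi's estimate, on this circle
$$|\p_t\log|X_1||\le CL^{-2},\qquad|\p_t\omega|\le C|\nabla\Ric||X_1|\le C\eta L^{-2}.$$
We use $\sigma=\log L$ as a backward time. By Lemma~\ref{toric}(iii), $|dt/d\sigma|\le4\delta L^2$, so
\begin{equation}\label{ode}
\Big|\frac{d}{d\sigma}\log\eta+1\Big|\le C_1\delta,\qquad\Big|\frac{d\omega}{d\sigma}\Big|\le C_1\delta\eta .
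\end{equation}
Fix $\delta_0<w$ with $C_1\delta_0\le1/2$. On any interval $[\sigma_1,\sigma]$ on which $\delta\le\delta_0$, we obtain
$$\eta(\sigma)\le\eta(\sigma_1)e^{-(\sigma-\sigma_1)/2},\qquad|\omega(\sigma)-\omega(\sigma_1)|\le\eta(\sigma_1),$$
and hence $\delta(\sigma)\le C\delta(\sigma_1)$. Starting where $\delta$ is sufficiently small, we see that $\delta\le\delta_0$ for all large $\sigma$, and in fact $\delta\to0$. Thus $\omega\to0$, and letting $\sigma\to\infty$ above gives $\omega(\sigma_1)\le\eta(\sigma_1)$ for all large $\sigma_1$. So $\delta\le C\eta$, which is integrable in $\sigma$. By \eqref{ode}, $\eta L$ is bounded, and therefore so is $\Phi_1=\delta L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
Suppose first that the isometry group contains no two-torus. Then its identity component is $SU(2)$ or $SO(3)$, and the flow is homogeneous or rotationally symmetric \cite{Neumann}. A homogeneous flow satisfies $\p_tR\ge\frac23R^2$ and is of Type I. So the metrics have the form $ds^2+\psi^2g_{\Sp^2}$, with $|\psi'|\le1$. If $|\Rm|\le r^{-2}$ on $B(x,r)$, then in this ball $|\psi'|\ge1/2$ wherever $\psi\le r/2$. Hence $\psi\ge r/4$ at some point within distance $r/2$ of $x$, and $\Vol B(x,r)\ge C^{-1}r^3$. The flow is thus $\kappa$-noncollapsed, and it is Perelman's solution by Theorem~\ref{known}.

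The pancake of \cite{BBLL} is torus invariant. Since it has $\mathrm{Cigar}\times\R$ as a backward limit, it is of Type II, and it is not a sausage by Proposition~\ref{structure}. It remains to show that any two flows as in Proposition~\ref{girth} agree up to isometry and scaling.

We first check that such a flow has cigar edges. Backward limits along which $s\to\infty$ are flat. A limit based on $\{s=0\}$ carries the bounded Killing field $X_1$, which vanishes at the base point and rotates with unit speed there. So it is not flat. It is not positively curved either, because the tangent planes of the orbits have curvature $-\det S\le s^{-1}(L-s)^{-1}\to0$. It is not a cap, since the flow is not a sausage. By Lemma~\ref{limits} it is some $\mathcal C_\ell$. Its rotation field is $X_1$, so $\ell\le\ell_0:=\sup_t\Phi_1$. It follows that $|\rho-s|\le C$, and (E1) and (E2) hold.

Now apply Proposition~\ref{flat}. The set $U$ is a connected invariant neighbourhood of $\{s=L\}$. The Killing field $X_1$ is bounded for the complete flat metric $g_\infty$, hence parallel. If $r$ denotes the $g_\infty$-distance to $\{s=L\}$, then after scaling the flow,
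$$g_\infty=dr^2+d\vartheta_1^2+r^2d\vartheta_2^2 .$$
Fix a large $s_0$, and let $r_0(t)$ be the value of $r$ on $\{s=s_0\}$. This is continuous in $t$ and tends to infinity as $t\to-\infty$. In a backward limit $\mathcal C_\ell$ based on $\{s=0\}$, the fields $X_2/r_0$ subconverge to a Killing field $Y$. By the last assertion of Proposition~\ref{flat}, $X_1$ and $Y$ are orthonormal for the flat limit of \eqref{model}. So $\ell=1$ and $Y=\pm\p_\zeta$. Consequently, as $t\to-\infty$,
\begin{enumerate}
\item[(1)] the Gram matrix of $X_1/s$ and $X_2/r_0$ converges to $\operatorname{diag}(s^{-2}\tanh^2s,1)$, uniformly for bounded $s$;
\item[(2)] $r_0-r$ converges to $\log(\sinh s/\sinh s_0)$, smoothly for bounded $s\ge s_0$.
\end{enumerate}

Let $h(t)$ be a second such flow, normalized in the same way and with the same $s_0$. Choose $t_i,t_i'\to-\infty$ with $r_0(t_i)=\tilde r_0(t_i')$. Let $\Psi_i$ preserve the angles $\vartheta_j$, preserve $s$ on $\{s\le s_0\}$, and preserve $r$ on $\{s\ge s_0+1\}$. By (2) the two prescriptions differ by $o(1)$ in $C^1$ on $[s_0,s_0+1]$, so we may interpolate between them to obtain a diffeomorphism. By (1) and (2), $\Psi_i^*h(t_i')-g(t_i)$ tends to zero for bounded $s$, and by \eqref{eq:flat} it is $O(s^{-2})$ for large $s$. All the hypotheses of Proposition~\ref{rigid} hold, so the flows are isometric.
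\end{proof}

\end{document}
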